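# Gaussian free field universality for all real-valued convex random surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sheffield proved that every real-valued random surface with a periodic convex nearest-neighbour potential has a strictly convex surface tension $\sigma$, and a unique minimal gradient phase $\mu_u$ of each interior slope $u$. In the same generality, and in every dimension $d\ge2$, we prove three stronger statements. The surface tension is $C^2$ with positive definite Hessian. The phase $\mu_u$ scales to the Gaussian free field with stiffness $D^2\sigma(u)$. For $d\ge3$ the phase $\mu_u$ is localized. The potentials may be asymmetric and may have flat pieces, corners, linear growth and hard constraints.

## 1. Results

### Setting

Fix $d\ge2$ and $\mathcal L=m\mathbb Z^d$ with $m\ge2$. Each oriented edge $e=(x,y)$ of $\mathbb Z^d$ carries a convex function $V_e:\mathbb R\to[0,\infty]$ with $V_e(t)\to\infty$ as $|t|\to\infty$. The family is $\mathcal L$-periodic, and $V_{(y,x)}(t)=V_{(x,y)}(-t)$. These are the real-valued *simply attractive potentials* of [Sh].

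Write $\eta_e=\nabla_e\phi=\phi_y-\phi_x$ and $\ell_p(x)=p\cdot x$. Sums over edges count each unoriented edge once. Let $U$ be the set of $u\in\mathbb R^d$ for which there is a $\phi^0$ such that $\phi^0-\ell_u$ is $\mathcal L$-periodic and each $\nabla_e\phi^0$ is interior to $\{V_e<\infty\}$. This is the interior of the set where $\sigma$ is finite.

For $L\in m\mathbb N$ let $\mathbb T=\mathbb Z^d/L\mathbb Z^d$. Consider surfaces $\phi=\ell_u+\chi$, with $\chi:\mathbb T\to\mathbb R$ taken modulo constants, and set
$$H=\sum_{e\subset\mathbb T}V_e(\eta_e),\qquad \mu_{L,u}=Z^{-1}e^{-H}d\chi,\qquad \sigma_L(u)=-L^{-d}\log Z .$$
Here $d\chi$ is Lebesgue measure in the coordinates $\chi_x-\chi_0$.

Sheffield [Sh, Theorems 8.6.2, 8.6.3] proved that $\sigma$ is strictly convex on $U$, and that for each $u\in U$ there is a unique ergodic gradient Gibbs measure $\mu_u$ of slope $u$ and minimal specific free energy.

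**Main Theorem.** *For every such potential the following hold.*

**(A)** *$\sigma\in C^2(U)$, and $D^2\sigma(u)$ is positive definite for every $u\in U$.*

**(B)** *For $u$ in a compact subset of $U$ there are constants $C,L_0$ with the following property. Let $\mu=\mu_u$, or $\mu=\mu_{L,u}$ with $L\ge L_0$. Every $C^1$ Lipschitz function $F$ of finitely many $\eta_e$ satisfies*
$$\operatorname{Var}_\mu F\le C\sum_e\|\partial F/\partial\eta_e\|_{L^3(\mu)}^2 .\tag{1.1}$$
*In particular, $\operatorname{Var}_\mu\langle f,\phi\rangle\le C\langle f,(-\Delta)^{-1}f\rangle$ for finitely supported $f$ with sum zero. If $d\ge3$, then $\mu_u$ is the gradient of a Gibbs measure on heights with $\sup_x\operatorname{Var}\phi_x<\infty$.*

**(C)** *Let $u\in U$ and $a=D^2\sigma(u)$. Let $f_n:\mathbb Z^d\to\mathbb R$ be finitely supported with sum zero, and put $\hat f_n(k)=\sum_xf_n(x)e^{-ik\cdot x}$. Suppose that*
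$$\|f_n\|_{\ell^2}\to0,\qquad \int_{[-\pi,\pi]^d}\frac{|\hat f_n(k)|^2}{k\cdot ak}\,\frac{dk}{(2\pi)^d}\to q<\infty .\tag{1.2}$$
*Then under $\mu_u$ the variable $\langle f_n,\phi\rangle$, once centred, converges in law to $N(0,q)$, and its variance tends to $q$. The same holds under $\mu_{L_n,u}$ for any $L_n\to\infty$ and $f_n$ on the torus. In that case the integral is replaced by $L_n^{-d}\sum_{k\ne0}$ over the torus frequencies in $(-\pi,\pi]^d$.*

Two cases of (C) are worth stating. For $g\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, the centred version of $n^{-d/2}\sum_xg(x/n)\cdot\nabla\phi(x)$ converges to a Gaussian of variance
$$\int_{\mathbb R^d}\frac{|k\cdot\hat g(k)|^2}{k\cdot ak}\,\frac{dk}{(2\pi)^d}.\tag{1.3}$$
This is convergence to the Gaussian free field. For $d=2$, taking $f=(1_x-1_0)/\sqrt{\log|x|}$ shows that $\phi_x-\phi_0$ is asymptotically normal, with
$$\operatorname{Var}_{\mu_u}(\phi_x-\phi_0)\sim\frac{\log|x|}{\pi\sqrt{\det D^2\sigma(u)}}\qquad(|x|\to\infty).$$

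Part (B) proves Sheffield's conjecture that real-valued simply attractive models have no rough phases for $d\ge3$ [Sh, §10.2.2]. Part (C) proves the real-valued case of his free field conjecture [Sh, §10.1.2], in infinite volume and on tori, and extends it to all $d\ge2$.

### Previous results

*Uniformly convex potentials.* Suppose $0<c\le V''\le C$. Variance bounds are due to Brascamp, Lieb and Lebowitz [BLL], and uniform convexity of $\sigma$ to [DGI, GOS]. The free field limit is due to Naddaf and Spencer [NS] and Giacomin, Olla and Spohn [GOS]. Armstrong and Wu [AW1] proved $\sigma\in C^2$ and identified $D^2\sigma$ with the stiffness, for Hölder continuous $V''$. Armstrong and Dario [AD] weakened the smoothness needed for $\sigma\in C^2$.

*Variance bounds for other potentials.* Magazinov and Peled [MaP] treat even convex $V$ with $V''>0$ almost everywhere. Dario [D1] treats convex $C^2$ potentials whose second derivative grows like a power. Sellke [Se] treats, at zero slope, even $V$ with $V'(t)\ge\min(\varepsilon t,(1+\varepsilon)/t)$. None of these covers the hammock potential $V=\infty\cdot1_{\{|t|>1\}}$, which gives uniformly random real Lipschitz functions. Part (B) does.

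*Surface tension for other potentials.* Dario [D2] obtained a $C^{1,1}$, uniformly convex surface tension for a related class of $C^2$ potentials with power growth. Lammers and Tassy [LT] extended strict convexity to monotone Lipschitz models.

*Free field limits for other potentials.* These are known in the following cases:

- convex potentials with $V''$ bounded below but not above [AT];
- the continuous solid-on-solid model [AW2];
- at zero slope, even potentials with $V'(t)\ge\alpha t$ and bounded $V''$, not necessarily convex [BCS];
- the hammock potential in planar domains of the triangular lattice [OA], where convergence to $\mathrm{SLE}_4$ is also proved.

What is new is that (A)–(C) hold for every convex potential, at every interior slope, in every dimension $d\ge2$. We do not treat non-convex potentials, fixed boundary values or integer heights. For recent progress on integer heights see [AGP].

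### Method

We use the Helffer–Sjöstrand identity [HS, NS], in which the $V_e''$ act as conductances. These may vanish or be singular, so we prove estimates that involve no bound on $V''$.

- Section 3 bounds the joint density of the gradients on any forest. This gives Peierls estimates without symmetry. For related bounds in symmetric models see [CP].
- Section 4 handles vanishing conductances by using derivatives in the field variables. This is a static counterpart of the time averaging in [MO, D1].
- Section 5 handles singular conductances by configuration-dependent cutoffs, in the spirit of [MiP]. It is also inspired by the fact that convolutions of several densities can have finite Fisher information [BCG].
- Section 6 homogenizes. It uses cell problems (compare [AW1]), truncation by pyramids as in [Sh], and a Stein-type integration by parts as in [Ch].

From [Sh] we also need that, for $u\in U$,
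$$\sigma_L(u)\to\sigma(u),\qquad \mu_{L,u}\to\mu_u\ \text{ locally.}\tag{1.4}$$
Indeed, $\liminf\sigma_L=\sigma$ is [Sh, Corollary 6.1.5]. The bound $\limsup\sigma_L\le\sigma$ follows from [Sh, Theorem 6.1.1], because the pinned configurations used there extend to the torus at energy cost $O(L^{d-1})$. Subsequential local limits exist and have slope $u$ and specific free energy at most $\sigma(u)$ [Sh, Lemma 4.2.6 and §8.2.4]. Strict convexity and uniqueness force them to equal $\mu_u$.

## 2. Regular models

A *regular model* is a measure $\mathbb P=\mu_{L,u}$ whose potentials are smooth, satisfy $0<\inf V_e''\le\sup V_e''<\infty$, and obey
$$V_e(t)\ge |t|/K-K\quad(t\in\mathbb R),\qquad V_e(\nabla_e\phi^0+t)\le K\quad(|t|\le1/K)\tag{2.1}$$
for some $\phi^0$ with $\phi^0-\ell_u$ $\mathcal L$-periodic.

In Sections 2–6 all models are regular. **Constants $c,C$ depend only on $d,m,K$ and on indicated parameters, never on the bounds for $V''$.** We assume $L\ge L_0(d,m,K)$.

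Write $V_e',V_e''$ for the values at $\eta_e$, and $\|\cdot\|_j$ for the $L^j(\mathbb P)$ norm. Let $Q_r(x)=x+[-r,r]^d$ and $\theta_z\phi=\phi(\cdot+z)$. The measure $\mathbb P$ is invariant under $\theta_z$ for $z\in\mathcal L$.

We use three standard facts about log-concave laws.

- **(L1)** Marginals of log-concave functions are log-concave (Prékopa). A real log-concave variable satisfies $\|\xi\|_j\le Cj\|\xi\|_1$ (Borell).
- **(L2)** A log-concave vector $\xi$ satisfies $\operatorname{Var}g(\xi)\le C\,\mathbb E|\xi-\mathbb E\xi|^2\,\mathbb E|\nabla g(\xi)|^2$, with $C$ universal [Bo].
- **(L3)** If log-concave densities converge weakly to a density, then the limit is log-concave, and the convergence holds in total variation and for all moments [CS, Proposition 2].

Let $\partial_x=\partial/\partial\chi_x$, with $x$ read modulo $L$. A *field* is a family $v=(v_x)_{x\in\mathbb Z^d}$ of functions in the Sobolev space $H^1(\mathbb P)$. It is *periodic* if $v_x$ depends only on $x$ modulo $L$. Its local energy is the random variable
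$$\mathcal E_x(v)=\sum_{e=(x,x+\mathbf e_i),\ 1\le i\le d}V_e''\,(\nabla_ev)^2+\sum_{y\in\mathbb T}(\partial_yv_x)^2 .$$
If $v-\ell_p$ is periodic for some $p$, put
$$\mathcal E(v)=\sum_{x\in\mathbb T}\mathbb E\,\mathcal E_x(v),\qquad I(v)=\mathbb E\sum_{e\subset\mathbb T}V_e''(\nabla_ev)^2+\mathbb E\sum_{x,y\in\mathbb T}\partial_yv_x\,\partial_xv_y .$$
Clearly $I(v)\le\mathcal E(v)$.

For a periodic field $X$ let $\partial^*X=\sum_{x\in\mathbb T}(X_x\partial_xH-\partial_xX_x)$. Integration by parts gives the standard identities
$$\mathbb E[F\,\partial^*X]=\mathbb E\sum_{x\in\mathbb T}X_x\partial_xF,\qquad \mathbb E(\partial^*X)^2=I(X).\tag{2.2}$$
The Hessian of $H$ is bounded above and below. Hence each $F\in L^2$ has a unique periodic field $v^F$ of gradient form $v^F_x=\partial_x\Psi$ with $\partial^*v^F=F-\mathbb EF$. The matrix $(\partial_yv^F_x)$ is symmetric, so
$$\operatorname{Var}F=\mathcal E(v^F).\tag{2.3}$$

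Let $a_L=D^2\sigma_L(u)$ and $P=\sum_eV_e'\nabla_e\ell_p$. Differentiation gives
$$L^d\,p\cdot a_Lp=\mathbb E\sum_eV_e''(\nabla_e\ell_p)^2-\operatorname{Var}P.$$
Expanding $\mathbb E(P-\mathbb EP+\partial^*X)^2\ge0$ by (2.2), we obtain
$$L^d\,p\cdot a_Lp\le I(\ell_p+X)\quad\text{for all periodic }X,\qquad L^d\,p\cdot a_Lp=\mathcal E(w^p),\tag{2.4}$$
where $w^p=\ell_p-v^P$. By uniqueness, $w^p_{x+z}=w^p_x\circ\theta_z+p\cdot z$ for $z\in\mathcal L$. Finally, for $F$ as in (B),
$$p\cdot\nabla_u\mathbb EF=\mathbb E\sum_e\frac{\partial F}{\partial\eta_e}\nabla_e\ell_p-\operatorname{Cov}(F,P)=\mathbb E\sum_e\frac{\partial F}{\partial\eta_e}\nabla_ew^p .\tag{2.5}$$

## 3. A density bound

Put $\tau_e=\mathbb EV_e'$ and
$$W_e(t)=V_e(t)-\tau_et-\min_s\,(V_e(s)-\tau_es)\ge0 .$$

**Lemma 3.1.** *We have $\mathbb E|\eta_e|\le C$ and $\mathbb E[|V_e'|(1+|\eta_e|)]\le C$. There is a constant $C_0$ such that, for every forest $B$ in $\mathbb T$, the density of $\eta_B=(\eta_e)_{e\in B}$ is at most $\prod_{e\in B}C_0e^{-W_e(t_e)}$.*

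*Proof. Moments.* Let $J_e=V_e'\cdot(\eta_e-\nabla_e\phi^0)$. Evaluate the tangent line of $V_e$ at $\eta_e$ at the two points $\nabla_e\phi^0\pm1/K$. This gives
$$J_e\ge V_e(\eta_e)+|V_e'|/K-K\ge-K .$$
Integration by parts gives $\sum_e\mathbb EJ_e=L^d-1$. By periodicity, $\mathbb E|J_e|\le C$ for each $e$. Since $\nabla\phi^0$ is bounded by (2.1), the moment bounds follow.

*Entropy.* Let $\operatorname{Ent}$ denote differential entropy. Restricting to $|\phi-\phi^0|\le1/(2K)$ shows $\log Z\ge-CL^d$. So the total entropy $\log Z+\mathbb EH$ is at least $-CL^d$.

The sites of $x+\mathcal L$ are pairwise non-adjacent, so their heights are conditionally independent given the other heights. The other sites form a connected graph. Using the gradients on a spanning tree of that graph and $\mathbb E|\eta_e|\le C$, their height differences have entropy at most $CL^d$. By the chain rule and periodicity,
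$$\operatorname{Ent}(\phi_x\mid\text{all other heights})\ge-C .$$
Order the edges of $B$ so that each has an endpoint on no earlier edge. Conditioning reduces entropy, so the chain rule gives $\operatorname{Ent}(\eta_B)\ge-C|B|$.

*Density.* By (L1), the density of $\eta_B$ has the form $f(t)=\exp(-\sum_BV_e(t_e)-\Psi(t))$ with $\Psi$ convex. Take expectations in
$$\Psi(t)\ge\Psi(\eta_B)+\nabla\Psi(\eta_B)\cdot(t-\eta_B).$$
Since $\mathbb E\nabla\log f(\eta_B)=0$ and $\mathbb E[\eta_B\cdot\nabla\log f(\eta_B)]=-|B|$, we get
$$\log f(t)\le-\sum_B\big(V_e(t_e)-\tau_et_e\big)+\sum_B\mathbb E\big[V_e(\eta_e)-V_e'\eta_e\big]+|B|-\operatorname{Ent}(\eta_B).$$
Convexity gives $\mathbb E[V_e(\eta_e)-V_e'\eta_e]\le V_e(s)-\tau_es$ for every $s$. Minimize over $s$. ∎

For a forest $B$, define the *cost* of the event $\{\eta_e\in A_e\ \forall e\in B\}$ as $\prod_BC_0\int_{A_e}e^{-W_e}$. Costs bound probabilities, and they multiply over vertex-disjoint forests.

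Define the *slack* of an edge by
$$s_e=\min\Big\{1,\ \inf_{t\in\mathbb R}\big(|\eta_e-t|+1/|V_e'(t)|\big)\Big\}.$$
It is a positive 1-Lipschitz function of $\eta_e$, and
$$|V_e'(\eta_e+t)|\le2/s_e\qquad\text{for }|t|\le s_e/2.\tag{3.1}$$

Let $\varepsilon\le c$. Since $|\tau_e|\le C$, the set $\{|V_e'|>1/\varepsilon\}$ consists of two half-lines along which $W_e\ge0$ grows with slope at least $1/(2\varepsilon)$. If $s_e<\varepsilon$, then $\eta_e$ lies within $\varepsilon$ of this set. Hence
$$\{s_e<\varepsilon\}\text{ has cost at most }C\varepsilon.\tag{3.2}$$

Call $e$ *stiff* if $s_e<\varepsilon_0$. Consider the event that some self-avoiding path of $2N$ edges from a given vertex has at least $N$ stiff edges. We fix the constant $\varepsilon_0$ so small that this event is covered by events of total cost at most
$$(2d)^{2N}2^{2N}(C\varepsilon_0)^N\le2^{-N}.\tag{3.3}$$

## 4. Coercivity

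This section proves the following substitute for a lower bound on $V''$.

**Proposition 4.1.** *For every field $v$ and every edge $e=(x,y)$,*
$$\|\nabla_ev\|_{3/2}^2\le C\sum_{z\in\mathbb Z^d}e^{-c|z-x|}\,\mathbb E\,\mathcal E_z(v).$$

### Good edges

By (2.1) and convexity there are constants $M_0,c_0>0$ such that $V_e'(t)\ge c_0$ and $V_e'(-t)\le-c_0$ for $t\ge M_0$.

Take parameters $M\ge M_0$ and $\delta>0$. Set $T=2M+1$ and $N=\lceil2T/\varepsilon_0\rceil$. For $e=(x,y)$ let $\Delta_e$ be the set of vertices within graph distance $2N$ of $\{x,y\}$. Call $e$ *good* if all the following hold, and *bad* otherwise:

- **(G1)** $|\eta_e|\le M$;
- **(G2)** every self-avoiding path of $2N$ edges from $x$ or $y$ has fewer than $N$ stiff edges;
- **(G3)** $s_{e'}\ge\delta$ for all edges $e'$ in $\Delta_e$.

The parameters will be constants, so we may assume that $\Delta_e$ is small compared with the torus.

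Suppose $e$ is good. Let $n(z)$ be the least number of non-stiff edges on a path from $\{x,y\}$ to $z$, and put $\zeta=(1-n/N)_+$. Then $\zeta_x=\zeta_y=1$ and $|\nabla\zeta|\le1/N$. Also $\nabla\zeta=0$ on stiff edges, and by (G2) $\zeta$ vanishes at distance $2N$ or more from $\{x,y\}$.

Let $A\subset\Delta_e$ contain $x$ but not $y$. Let $\Pi$ be the set of edges oriented from $A$ to $\Delta_e\setminus A$. Define $\psi=\zeta1_A$ and
$$\Lambda(t)=\sum_{e'\in\Pi}\Big[V_{e'}(\eta_{e'}+t\nabla_{e'}\psi)-V_{e'}(\eta_{e'})-tV_{e'}'(\eta_{e'})\nabla_{e'}\psi\Big].$$
The function $\Lambda$ is convex, with $\Lambda(0)=\Lambda'(0)=0$. On $\Pi$ we have $-1\le\nabla\psi\le0$, and $\nabla_e\psi=-1$.

For every measurable $G\ge0$ and every measurable choice $A=A(\phi)$,
$$\mathbb E\Big[1_{\{e\text{ good}\}}\int_{-T}^TG(\phi+t\psi)\,e^{-\Lambda(t)}\,dt\Big]\le C_{M,\delta}\,\mathbb EG.\tag{4.1}$$
To see this, let $|t|\le T$. Outside $\Pi$, only non-stiff gradients change, each by at most $\varepsilon_0/2$. On $\Pi$ we have $|V'|\le2/\delta$. So (3.1) gives $H(\phi+t\psi)\le H(\phi)+\Lambda(t)+C_{M,\delta}$. The function $\psi$ takes at most $C_M$ possible values. Summing over these and using translation invariance of Lebesgue measure proves (4.1).

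**Lemma 4.2.** $\ \mathbb E[1_{\{e\text{ good}\}}(\nabla_ev)^2]\le C_{M,\delta}\sum_{z\in\Delta_e}\mathbb E\,\mathcal E_z(v)$.

*Proof.* Let $G=\sum_{z\in\Delta_e}\mathcal E_z(v)$. Since we may replace $v$ by $-v$, it suffices to treat configurations with $v_x>v_y$.

Between $v_y$ and $v_x$, the values of $v$ on $\Delta_e$ leave a gap of length at least $|\nabla_ev|/|\Delta_e|$. Let $A$ consist of the vertices whose values lie above the gap. Put $g(t)=\min_{e'\in\Pi}|\nabla_{e'}v(\phi+t\psi)|$, which is absolutely continuous for almost every $\phi$. Then
$$g(0)\ge|\nabla_ev|/|\Delta_e|,\qquad \Lambda''(t)g(t)^2+g'(t)^2\le C_M\,G(\phi+t\psi).$$
The edge $e$ alone gives $\Lambda'(T)-\Lambda'(-T)\ge2c_0$. So there is an interval $\mathcal J\subset[-T,T]$ with endpoint $0$ and $\int_{\mathcal J}\Lambda''=c_0$. On $\mathcal J$ we have $\Lambda\le c_0T$. Therefore
$$c_0g(0)^2\le2\int_{\mathcal J}\Lambda''g^2+2c_0T\int_{\mathcal J}g'^2\le C_M\int_{-T}^TG(\phi+t\psi)e^{-\Lambda(t)}dt .$$
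Now apply (4.1). ∎

### Bad edges do not percolate

When $V_e$ grows linearly, $W_e$ can be almost flat on a half-line. The next lemma deals with this. Call an oriented edge *confining* if $V_e'(M_1)-\tau_e\ge c_1$.

**Lemma 4.3.** *The constants $M_1,c_1>0$ can be chosen so that, for every oriented edge $(x,y)$, some directed path of at most $C$ confining edges leads from $x$ to $y$.*

*Proof.* By Lemma 3.1, (3.2) and (3.3), we can choose constants $M$, $\delta$ and $M'\ge M$, for this proof only, so that the following event has probability at least $1/2$: the edge $e=(x,y)$ is good, and $|\eta|\le M'$ on $\Delta_e$.

Fix a deterministic $A$ as above and $M_1\ge M'$. Put
$$G=\sum_{e'\in\Pi}\big(V_{e'}'(M_1)-V_{e'}'(\eta_{e'})\big)_+ .$$
On the chosen event, $G(\phi+t\psi)\ge\Lambda'(t)$ for $t\ge0$, and $G(\phi+t\psi)\ge2c_0$ for $t\in[T-1,T]$. Use the first bound if $\Lambda(T)\ge1$, and the second otherwise. In both cases $\int_0^TG(\phi+t\psi)e^{-\Lambda(t)}dt\ge c$. By (4.1), $\mathbb EG\ge c$, with $c$ independent of $M_1$ and $A$.

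On the other hand, Lemma 3.1 gives
$$\mathbb E\big(V_{e'}'(\eta_{e'})-V_{e'}'(M_1)\big)_+\le\mathbb E\big[|V_{e'}'|1_{\{\eta_{e'}>M_1\}}\big]\le C/M_1 .$$
So if $M_1$ is large and $c_1$ is small, then $\Pi$ contains a confining edge for every $A$. Consequently the set of vertices reachable from $x$ along confining edges in $\Delta_e$ must contain $y$. ∎

Call two edges *linked* if they lie on a common plaquette (unit square). Let $\mathcal C(e)$ be the linked component of bad edges containing $e=(x,y)$; it is empty if $e$ is good. Let $r(e)$ be the least $r\ge2$ such that $Q_r(x)$ contains every plaquette having an edge in $\mathcal C(e)$, with $r(e)=\infty$ if there is none.

**Lemma 4.4.** *The constants $M,\delta$ can be chosen so that $\mathbb P(r(e)>r)\le Ce^{-cr}$ for $r\le L/4$.*

*Proof.* Take $M$ large. If (G1) fails, Lemma 4.3 provides a confining edge $e'$ within distance $C$ with $\eta_{e'}>M/C$. This event has cost at most $Ce^{-cM}$, because $W_{e'}\ge0$ has slope at least $c_1$ beyond $M_1$.

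Partition $\mathbb Z^d$ into blocks of side $b$, with $4N\le b\le CM$. By the previous paragraph, (3.2) and (3.3), the event that a given block meets a bad edge is covered by events on forests within distance $b$ of the block. Their total cost is at most
$$\varpi=CM^d\big(e^{-cM}+2^{-N}+\delta\big).$$
We can make $\varpi$ arbitrarily small by choosing first $M$ and then $\delta$.

If $r(e)>r$, there is a self-avoiding sequence of $j=\lfloor r/b\rfloor-3$ touching blocks, starting next to $e$, each of which meets a bad edge. At least $4^{-d}j$ of them have pairwise disjoint $b$-neighbourhoods in $\mathbb T$. Since costs multiply, the probability is at most $C(3^d\varpi^{4^{-d}})^j$. ∎

From now on $M$ and $\delta$ are fixed as in Lemma 4.4.

### Local maxima

For a finite connected set $S$ with outer vertex boundary $\partial S$, let
$$g_S=\Big(\min_Sv-\max_{\partial S}v\Big)_+ .$$
This is the length of the interval of levels $\lambda$ for which $S$ is a component of $\{v>\lambda\}$. Let $\Gamma_r(v)$ be the sum of $g_S$ over all connected $S\subset Q_r(x)$.

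**Lemma 4.5.** *For $2\le r\le L/4$, we have $\|\Gamma_r(v)\|_{7/4}^2\le Cr^C\sum_{z\in Q_{r+1}(x)}\mathbb E\,\mathcal E_z(v)$.*

*Proof.* First take a probability density $e^{-h}$ on $\mathbb R$ with $h''$ bounded above and below by positive constants, and with variance $\alpha^2$. Let $G'=g$. By (L2) and the one-dimensional form of (2.2),
$$\mathbb Eg^2=\operatorname{Cov}(G,\,h'g-g')\le C\alpha\,(\mathbb Eg^2)^{1/2}\,\mathbb E[h''g^2+g'^2]^{1/2}.$$
Thus $\alpha^{-2}\mathbb Eg^2\le C\,\mathbb E[h''g^2+g'^2]$.

Apply this to $g_S$ under the conditional law on each line $\phi+\mathbb R1_S$, and call the conditional variance $\alpha_S^2$. Here $h''$ is the sum of $V_{e'}''$ over the boundary edges of $S$, and $g_S\le|\nabla_{e'}v|$ on each of these edges. The derivative of $g_S$ vanishes almost everywhere on $\{g_S=0\}$. Hence
$$\mathbb E[g_S^2/\alpha_S^2]\le Cr^d\,\mathbb E\Big[1_{\{g_S>0\}}\sum_{z\in Q_{r+1}(x)}\mathcal E_z(v)\Big].$$

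Let $\nu=|Q_r(x)|$. In each configuration at most $\nu$ sets have $g_S>0$. Indeed, if $z$ minimizes $v$ on such a set $S$, then $S$ is the component of $z$ in $\{v\ge v_z\}$. It follows that
$$\mathbb E\sum_Sg_S^2/\alpha_S^2\le Cr^{2d}\sum_{z\in Q_{r+1}(x)}\mathbb E\,\mathcal E_z(v),\qquad \Gamma_r(v)\le\nu^{1/2}\Big(\max_S\alpha_S\Big)\Big(\sum_Sg_S^2/\alpha_S^2\Big)^{1/2}.$$
Each $\alpha_S^2$ is a conditional variance of some $\eta_{e'}$. So $\|\alpha_S\|_j\le Cj$ for $j\ge2$, by Jensen's inequality and (L1). Taking $j=14\nu$ gives $\|\max_S\alpha_S\|_{14}\le2^{\nu/j}Cj\le C\nu$. Hölder's inequality with $\frac47=\frac12+\frac1{14}$ finishes the proof. ∎

*Proof of Proposition 4.1.* We claim that on $\{r(e)=r\}$,
$$|\nabla_ev|\le\sum_{e'\subset Q_r(x)}1_{\{e'\text{ good}\}}|\nabla_{e'}v|+\Gamma_r(v)+\Gamma_r(-v).\tag{4.2}$$
Take a level $\lambda$ between $v_x$ and $v_y$ that is not a value of $v$. Let $\Pi$ be the linked component of $e$ among the edges across which $v-\lambda$ changes sign. There are two cases.

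- Suppose $\Pi$ contains a good edge. The first good edge on a chain in $\Pi$ from $e$ lies in $Q_r(x)$, and $\lambda$ lies between the values of $v$ at its endpoints.
- Otherwise $\Pi\subset\mathcal C(e)$. Every plaquette contains an even number of edges of $\Pi$, so $\Pi$ is the edge boundary of a set of vertices. Since $\mathbb Z^d\setminus Q_r(x)$ is connected, this set can be taken inside $Q_r(x)$. It contains $x$ or $y$, and therefore contains the whole component of that vertex in $\{v>\lambda\}$ or $\{v<\lambda\}$.

Integrating over $\lambda$ proves (4.2).

Let $\mathcal R^2=\sum_ze^{-c|z-x|}\mathbb E\,\mathcal E_z(v)$, with $c$ small. By (4.2), Hölder's inequality and Lemmas 4.2, 4.4 and 4.5,
$$\|1_{\{r(e)\le L/4\}}\nabla_ev\|_{3/2}\le\sum_{r\le L/4}\mathbb P(r(e)=r)^{2/21}\,Cr^C\Big(\sum_{z\in Q_{r+C}(x)}\mathbb E\,\mathcal E_z(v)\Big)^{1/2}\le C\mathcal R .$$
By (L1), (L2) and Lemma 3.1, the Poincaré constant of $\mathbb P$ is at most $CL^C$. So $\|\nabla_ev\|_2\le\|\nabla_ev\|_1+CL^C\mathcal R$, and
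$$\|1_{\{r(e)>L/4\}}\nabla_ev\|_{3/2}\le Ce^{-cL}\big(\|\nabla_ev\|_{3/2}+L^C\mathcal R\big).$$
Add the two estimates. For $L\ge L_0$ the term $\|\nabla_ev\|_{3/2}$ on the right can be absorbed. ∎

**Corollary 4.6.** *Regular models satisfy (1.1), and $a_L\ge c$.*

*Proof.* By (2.2), Proposition 4.1 and (2.3),
$$\operatorname{Var}F=\sum_e\mathbb E\Big[\frac{\partial F}{\partial\eta_e}\nabla_ev^F\Big]\le\Big(\sum_e\|\partial F/\partial\eta_e\|_3^2\Big)^{1/2}(C\operatorname{Var}F)^{1/2}.$$
The spatial average of $\nabla w^p$ is $p$. So $L^d|p|^2\le\sum_e\|\nabla_ew^p\|_{3/2}^2\le C\mathcal E(w^p)$, and (2.4) applies. ∎

## 5. Test fields of bounded energy

A deterministic field may have very large energy, because $\mathbb EV_e''$ is not controlled. We replace it by a random local average.

For $z\in\mathbb Z^d$ and $0\le j\le4$, let $\Pi_j(z)$ be the edge boundary of $Q_j(z)$. Define
$$s_j(z)=\min_{e\in\Pi_j(z)}s_e,\qquad \Xi_z=\Big(\sum_js_j(z)\Big)^{-1},\qquad\omega_j(z)=\Xi_z\,s_j(z),\qquad b_z=\sum_j\omega_j(z)1_{Q_j(z)} .$$
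A choice of one edge from each of these five disjoint cuts is a forest. So (3.2) gives $\mathbb P(\Xi_z>1/\varepsilon)\le C\varepsilon^5$, and hence $\|\Xi_z\|_4\le C$. Also $|\partial_y\omega_j(z)|\le C\Xi_z$.

For deterministic $h:\mathbb Z^d\to\mathbb R$ put
$$h^\sharp_x=\frac{\sum_zb_z(x)h_z}{\sum_zb_z(x)} .$$
The denominator is at least $b_x(x)=1$. The value $h^\sharp_x$ is a convex combination of the values of $h$ on $Q_4(x)$, and it depends only on the gradients in $Q_9(x)$. The map $h\mapsto h^\sharp$ is linear, preserves constants, and commutes with shifts by $\mathcal L$.

Let $|\nabla h|_x$ be the maximum of $|\nabla_eh|$ over the edges of $Q_5(x)$. Subtract the constant $h_x$ from $h$ and use $|\nabla_eb_z|=\sum_j\omega_j(z)1_{\{e\in\Pi_j(z)\}}$. This gives
$$\mathcal E_x(h^\sharp)\le C|\nabla h|_x^2\,\kappa_x,\qquad \kappa_x=\sum_{z\in Q_5(x)}\Big(\Xi_z^2+\sum_j\omega_j(z)^2\sum_{e\in\Pi_j(z)}V_e''\Big).\tag{5.1}$$

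**Lemma 5.1.** *If $g\in H^1(\mathbb P)$ and $0\le g\le1$, then*
$$\mathbb E[g\kappa_x]\le C\|g\|_2+C\sum_{y\in Q_9(x)}\|\partial_yg\|_2 .$$
*In particular $\mathbb E\kappa_x\le C$.*

*Proof.* Fix $z$ and $j$. Let $\partial=\sum_{y\in Q_j(z)}\partial_y$ and $\omega=\omega_j(z)$. Then $\partial^2H=\sum_{e\in\Pi_j(z)}V_e''$, and (3.1) gives $\omega|\partial H|\le C\Xi_z$. Integrating by parts,
$$\mathbb E[g\omega^2\partial^2H]=\mathbb E\big[g\omega^2(\partial H)^2-\partial(g\omega^2)\,\partial H\big]\le C\,\mathbb E\big[g\,\Xi_z^2+|\partial g|\,\Xi_z\big].$$
Now use Cauchy–Schwarz and $\|\Xi_z\|_4\le C$. ∎

Taking $X=\ell_p^\sharp-\ell_p$ in (2.4) gives $a_L\le C$. By periodicity, $\mathbb E\,\mathcal E_x(w^p)\le C|p|^2$ for every $x$. With Corollary 4.6, Proposition 4.1 and (2.5), we conclude that
$$c\le a_L\le C,\qquad |\nabla_u\mathbb EF|\le C_F\quad\text{for }F\text{ as in (B)}.\tag{5.2}$$

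## 6. Homogenization

In this section we fix a sequence of regular models, indexed by $n$, with a common $K$. We assume that $L\to\infty$, that the models converge locally weakly to $\mu_u$, and that $a_L\to a$. Potentials and slopes may depend on $n$. We usually omit the index $n$.

Let $\mathcal F_Q$ be the $\sigma$-algebra generated by the gradients inside a cube $Q$.

**Lemma 6.1.** *Fix $r$ and $z\in\mathcal L\setminus\{0\}$. Let $G=G^n$ be $\mathcal F_{Q_r(0)}$-measurable, with $\sup_n\|G\|_{3/2}<\infty$. Then*
$$\lim_{t\to\infty}\limsup_n\Big\|\frac1t\sum_{0\le j<t}G\circ\theta_{jz}-\mathbb EG\Big\|_1=0 .$$

*Proof.* By Lemma 3.1 and (L3), the marginals on finite forests converge in total variation and in moments, and their limits are log-concave densities. In particular $\mu_u$ satisfies (1.1).

Thus, for $F$ as in (B) and finitely supported coefficients $c_x$,
$$\operatorname{Var}_{\mu_u}\Big(\sum_{x\in\mathcal L}c_xF\circ\theta_x\Big)\le C_F\sum_xc_x^2 .$$
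So the spectral measure of $F$ has a bounded density. By the Riemann–Lebesgue lemma and polarization, $\mu_u$ is mixing.

Consider the $\mu_u$-law of the gradients on a spanning tree of $Q_r(0)$ and on its translate by $jz$. By mixing and (L3), its total variation distance $\beta_j$ from the product of its two marginals tends to $0$. Hence, if $|G|\le b$,
$$\limsup_n|\operatorname{Cov}(G,G\circ\theta_{jz})|\le2b^2\beta_j .$$
This proves the lemma for uniformly bounded $G$. The general case follows by truncation. ∎

### Cell corrections

Let $R\in m\mathbb N$ and $Q=\{0,\dots,R-1\}^d$. Let $\operatorname{dist}(x)$ be the $\ell^\infty$ distance from $x$ to $\mathbb Z^d\setminus Q$. Put
$$Q^-=\{\operatorname{dist}\ge2\},\qquad Q^\circ=\{\operatorname{dist}>20\}.$$
A *cell correction* is an $\mathcal F_Q$-measurable field $Y$ that vanishes outside $Q^\circ$ and satisfies $|Y_x|\le R$.

For $x\in Q^\circ$, define $\mathcal E_x'$ like $\mathcal E_x$, but keep only the derivatives $\partial_y$ with $y\in Q^-$. For other $x$ let $\mathcal E_x'=\mathcal E_x$. Put
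$$\mathcal A(p,Y)=R^{-d}\sum_{x\in Q}\mathbb E\,\mathcal E_x'(\ell_p^\sharp+Y).$$
The omitted derivatives are the ones we cannot control. The next lemma shows that they do not contribute to $I$.

**Lemma 6.2.** *Take disjoint $\mathcal L$-translates of $Q$ in $\mathbb T$. On each, place a scalar multiple of a translated cell correction, and define $\mathcal E'$ there by translation. Let $h$ be deterministic with $L$-periodic gradient, and let $X$ be $h^\sharp$ plus the periodized sum of the corrections. Then*
$$I(X)\le\sum_{x\in\mathbb T}\mathbb E\,\mathcal E_x'(X).$$

*Proof.* Suppose $\partial_yX_x$ is omitted, so that $x\in Q^\circ$ and $y\notin Q^-$ for one of the cubes. If $y\notin Q$, then $\partial_yX_x=0$. If $y\in Q\setminus Q^-$, then $X_y=h_y^\sharp$ depends only on $Q_9(y)$, so $\partial_xX_y=0$. In both cases $\partial_yX_x\,\partial_xX_y=0$. Bound each remaining product by the mean of the two squares. ∎

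**Lemma 6.3.** *Let $p\in\mathbb R^d$ and $\alpha\ge0$. Suppose that fields $w=w^n$ satisfy the following conditions.*

1. *$\sup_{n,x}\mathbb E\,\mathcal E_x(w)<\infty$, and the average of $\mathbb E\,\mathcal E_x(w)$ over each fixed period cell has $\limsup_n$ at most $\alpha$.*
2. *$\|\nabla_{e+z}w-(\nabla_ew)\circ\theta_z\|_1\to0$ for each edge $e$ and each $z\in\mathcal L$.*
3. *$\mathbb E(w_z-w_0)\to p\cdot z$ for each $z\in\mathcal L$.*

*Then, along a subsequence of $n$, there are cell corrections $Y=Y^{R,n}$ with*
$$\limsup_{R\to\infty}\limsup_n\mathcal A(p,Y)\le\alpha .$$

*Proof.* Constants here may also depend on $p$ and on the supremum in condition 1. By Proposition 4.1, $\|\nabla_ew\|_{3/2}\le C$. For $x\in Q$ put
$$\tilde w_x=\mathbb E\Big[w_x-R^{-d}\sum_{x'\in Q}(w_{x'}-p\cdot x')\ \Big|\ \mathcal F_Q\Big].$$

*Step 1: energy.* For $F\in H^1(\mathbb P)$ and $y\in Q$,
$$\partial_y\mathbb E[F\mid\mathcal F_Q]=\mathbb E[\partial_yF\mid\mathcal F_Q]-\operatorname{Cov}(F,\partial_yH\mid\mathcal F_Q).$$
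For fixed $n$, the conditional variance of $\partial_yH$ is bounded, because $\partial_yH$ is Lipschitz and $H$ is uniformly convex. So $\tilde w_x\in H^1(\mathbb P)$.

If $y\in Q^-$, then $\partial_yH$ is $\mathcal F_Q$-measurable and the covariance vanishes. Subtracting the spatial average can only decrease $\sum_{x\in Q}(\partial_yw_x)^2$. Jensen's inequality therefore gives
$$\sum_{x\in Q^\circ}\mathbb E\,\mathcal E_x'(\tilde w)\le\sum_{x\in Q}\mathbb E\,\mathcal E_x(w).\tag{6.1}$$

*Step 2: sublinearity.* We show that, along a subsequence,
$$\lim_{R\to\infty}\limsup_n\ R^{-1}\max_{x\in Q}\|\tilde w_x-p\cdot x\|_1=0.\tag{6.2}$$
Take one edge $e$ from each $\mathcal L$-orbit, with its lower endpoint in $[0,m)^d$. Let $\xi_{e,r}=\mathbb E[\nabla_ew\mid\mathcal F_{Q_r(0)}]$. Pass to a subsequence along which all the norms $\|\xi_{e,r}\|_{3/2}$ converge. Their limits are bounded and nondecreasing in $r$. For $r'\ge r$, contractivity of conditional expectation gives
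$$\|\xi_{e,r}\|_{3/2}\le\big\|\tfrac12(\xi_{e,r}+\xi_{e,r'})\big\|_{3/2}\le\|\xi_{e,r'}\|_{3/2}.$$
Fix $\gamma>0$. By uniform convexity of $L^{3/2}$, there is an $r$ such that $\limsup_n\|\xi_{e,r'}-\xi_{e,r}\|_{3/2}\le\gamma$ for all $r'\ge r$.

Suppose $z\in\mathcal L$ and $Q_r(z)\subset Q$. Then $\mathcal F_{Q-z}$ lies between $\mathcal F_{Q_r(0)}$ and $\mathcal F_{Q_R(0)}$. Contractivity and condition 2 give
$$\limsup_n\big\|\mathbb E[\nabla_{e+z}w\mid\mathcal F_Q]-\xi_{e,r}\circ\theta_z\big\|_1\le\gamma .$$

By conditions 2 and 3, $\mathbb E(w_{x+m\mathbf e_i}-w_x)\to mp_i$ for every $x$. Sum the last display along a line and apply Lemma 6.1. We obtain $t\in m\mathbb N$, independent of $R$, such that
$$\limsup_n\|\tilde w_{x+t\mathbf e_i}-\tilde w_x-tp_i\|_1\le2\gamma t$$
whenever $\operatorname{dist}>r+m$ along the segment from $x$ to $x+t\mathbf e_i$.

For large $R$, any two points of $Q$ are joined by at most $dR/t$ such segments and $C(t+r)$ single edges. Moreover $\tilde w-\ell_p$ has average zero on $Q$. Hence
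$$\limsup_n\max_{x\in Q}\|\tilde w_x-p\cdot x\|_1\le2d\gamma R+C(t+r).$$
Since $\gamma$ is arbitrary, (6.2) follows.

*Step 3: truncation.* Let $\rho=(\operatorname{dist}-30)_+$. On $Q$ put
$$X=\operatorname{median}\big(\ell_p^\sharp-\rho^\sharp,\ \tilde w,\ \ell_p^\sharp+\rho^\sharp\big),$$
and put $X=\ell_p^\sharp$ elsewhere. Then $Y=X-\ell_p^\sharp$ is a cell correction, and it vanishes where $\operatorname{dist}\le26$.

Fix $\gamma>0$ and let $R$ be large. If $\operatorname{dist}(x)<\gamma R$, put $g_x=1$. Otherwise put
$$g_x=\min\Big\{1,\ \frac2{\gamma R}\sum_{|x'-x|\le1}\big|\tilde w_{x'}-(\ell_p^\sharp)_{x'}\big|\Big\}.$$
On $\{g_x<1\}$, the fields $X$ and $\tilde w$ agree at $x$ and its neighbours, and so do their derivatives almost everywhere. The median is 1-Lipschitz for the maximum norm. So (5.1) gives
$$\mathcal E_x'(X)\le1_{\{x\in Q^\circ\}}\,\mathcal E_x'(\tilde w)+Cg_x\kappa_x\qquad(x\in Q).$$

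The sites with $\operatorname{dist}(x)<\gamma R$ contribute at most $C\gamma R^d$ to $\sum_x\mathbb E[g_x\kappa_x]$. For the other sites use Lemma 5.1. By (6.2), $\|g_x\|_2\to0$ uniformly in $x$, as $n\to\infty$ and then $R\to\infty$. By (6.1) and Cauchy–Schwarz,
$$\sum_x\sum_{y\in Q_9(x)}\|\partial_yg_x\|_2\le CR^{d-1}/\gamma .$$
Together with (6.1), this gives $\limsup_R\limsup_n\mathcal A(p,Y)\le\alpha+C\gamma$. Let $\gamma\to0$. ∎

### The sharp variance bound

For a torus frequency $k\ne0$ put
$$F_k=\sum_{x\in\mathbb T}e^{ik\cdot x}\chi_x,\qquad S(k)=L^{-d}\,\mathbb E|F_k-\mathbb EF_k|^2 .$$

**Lemma 6.4.** *If $k=k_n\to0$, then $\limsup_n\,(k\cdot ak)\,S(k)\le1$.*

*Proof.* Suppose not. Then along a subsequence $k/|k|\to p$ and $1/(|k|^2S(k))\to\alpha<p\cdot ap$.

Consider the complex field $v=v^{F_k}/(|k|S(k))$. Its energy is the sum of the energies of its real and imaginary parts. By (2.3), $L^{-d}\mathcal E(v)\to\alpha$. Since $F_k\circ\theta_z=e^{-ik\cdot z}F_k$, uniqueness gives
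$$v_{x+z}=e^{ik\cdot z}\,v_x\circ\theta_z\qquad(z\in\mathcal L).$$
Thus $\mathbb E\,\mathcal E_x(v)$ is $\mathcal L$-periodic and bounded, and Proposition 4.1 gives $\|\nabla_ev\|_{3/2}\le C$.

By (2.2) applied to $\overline{F_k}$, the $\mathcal L$-periodic function $e^{-ik\cdot x}\mathbb Ev_x$ has average $1/|k|$. On the period cell at the origin, $\mathbb Ev_x=\mathbb Ev_0+O(1)$. Hence $|k|\,\mathbb Ev_0\to1$, and
$$\mathbb E(v_z-v_0)=(e^{ik\cdot z}-1)\,\mathbb Ev_0\to i\,p\cdot z\qquad(z\in\mathcal L).$$
So $w=\operatorname{Im}v$ satisfies the hypotheses of Lemma 6.3.

Tile all but a fraction $CR/L$ of $\mathbb T$ by translates of $Q$, and place the resulting correction $Y$ on each. By (2.4), Lemma 6.2 with $h=\ell_p$, (5.1) and Lemma 5.1,
$$p\cdot a_Lp\le\mathcal A(p,Y)+CR/L .$$
Let $n\to\infty$ and then $R\to\infty$. We get $p\cdot ap\le\alpha$, a contradiction. ∎

### The central limit theorem

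**Proposition 6.5.** *Let $f=f_n:\mathbb T\to\mathbb R$ have sum zero. Suppose $\|f\|_{\ell^2}\to0$ and $L^{-d}\sum_{k\ne0}|\hat f(k)|^2/(k\cdot ak)\to q$. Then $F=\langle f,\chi\rangle-\mathbb E\langle f,\chi\rangle$ converges in law to $N(0,q)$, and $\mathbb EF^2\to q$.*

*Proof.* Constants may depend on $q$. Choose $\lambda_n\to0$ with $\|f\|_{\ell^2}/\lambda_n\to0$. By Corollary 4.6, the part of $f$ with frequencies $|k|>\lambda_n$ contributes a variable of variance at most $C\|f\|_{\ell^2}^2/\lambda_n^2$. Its contribution to the sum defining $q$ obeys the same bound. So we may assume that $\hat f$ is supported in $\{|k|\le\lambda_n\}$.

Distinct small frequencies define distinct characters of $\mathcal L$, so the corresponding $F_k$ are uncorrelated. By Lemma 6.4,
$$\limsup_n\mathbb EF^2=\limsup_nL^{-d}\sum_{k\ne0}|\hat f(k)|^2S(k)\le q.\tag{6.3}$$

Define $h$ by $\hat h(0)=0$ and $\hat h(k)=\hat f(k)/(k\cdot ak)$ for $k\neq0$. Let $\nabla h(x)\in\mathbb R^d$ be its vector of forward differences. By Parseval's identity,
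$$\langle f,h\rangle\to q,\qquad\sum_x\nabla h(x)\cdot a\nabla h(x)\to q,\qquad\|\nabla h\|_{\ell^2}\le C,\qquad\|\nabla^2h\|_{\ell^2}\to0 .$$

It suffices to show that every subsequence has a further subsequence along which the proposition holds. By (2.4), $w^p$ satisfies the hypotheses of Lemma 6.3 with $\alpha=p\cdot ap$. By diagonal extraction we may assume that the conclusion of that lemma holds for a countable dense set of unit vectors $p$.

Fix $\gamma\in(0,1)$ and a finite $\gamma$-net of the sphere from this set. Fix $R$ so that, for all large $n$, each $p$ in the net has a correction $Y^p$ with $\mathcal A(p,Y^p)\le p\cdot ap+\gamma$.

Tile all but a fraction $CR/L$ of $\mathbb T$ by cubes $Q+z$, $z\in\mathcal L$. By averaging over translates of the tiling, we may assume that the sum of $|\nabla h|_x^2$ over the uncovered sites tends to $0$.

For each cube put $t_z=|\nabla h(z)|$, and choose $p_z$ in the net with $|\nabla h(z)-t_zp_z|\le\gamma t_z$. Place the correction $t_zY^{p_z}$ on that cube, and let $X$ be the periodic field of Lemma 6.2. Since $R$ is fixed and $\|\nabla^2h\|_{\ell^2}\to0$,
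$$\sum_zR^dt_z^2\,\mathcal A(p_z,Y^{p_z})\le q+C\gamma+o(1),\qquad\sum_z\sum_{x\in Q+z}|\nabla(h-\ell_{t_zp_z})|_x^2\le C\gamma^2+o(1).$$
On $Q+z$ write $h^\sharp=\ell_{t_zp_z}^\sharp+(h-\ell_{t_zp_z})^\sharp$. Apply the triangle inequality for the square root of the energy, and bound the second term by (5.1) and Lemma 5.1. Lemma 6.2 then gives
$$\mathbb E(\partial^*X)^2=I(X)\le q+C\gamma+o(1).\tag{6.4}$$

In every configuration, $\|X-h\|_{\ell^2}\le C_R\|\nabla h\|_{\ell^2}$. Since $\|f\|_{\ell^2}\to0$,
$$\langle f,X\rangle\to q\quad\text{uniformly in }\phi.\tag{6.5}$$
By (2.2), $\mathbb E[F\,\partial^*X]=\mathbb E\langle f,X\rangle\to q$. With (6.3) and (6.4), this yields
$$\limsup_n\mathbb E(F-\partial^*X)^2\le C\gamma .$$

Again by (2.2), $\mathbb E[e^{itF}\partial^*X]=it\,\mathbb E[e^{itF}\langle f,X\rangle]$. So, by (6.5), the function $\varphi_n(t)=\mathbb Ee^{itF}$ satisfies
$$|\varphi_n'(t)+qt\,\varphi_n(t)|\le C\sqrt\gamma+o(1),$$
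locally uniformly in $t$. Since $\gamma$ is arbitrary, $\varphi_n(t)\to e^{-qt^2/2}$. Fatou's lemma and (6.3) give $\mathbb EF^2\to q$. ∎

## 7. Proof of the Main Theorem

**Regularization.** Define $V_e^\varepsilon$ as follows. Take the Moreau envelope $\inf_s\{V_e(s)+(t-s)^2/(2\varepsilon)\}$, convolve it with a smooth even probability density supported in $[-\varepsilon,\varepsilon]$, and add $\varepsilon t^2$.

For small $\varepsilon$ and $u$ in a compact subset of $U$, this gives regular models with a common $K$. Also $V_e^\varepsilon\to V_e$ locally uniformly away from the endpoints of $\{V_e<\infty\}$. For fixed $L$, dominated convergence shows that $e^{-H^\varepsilon}\to e^{-H}$ in $L^1((1+|\chi|^2)d\chi)$, locally uniformly in $u\in U$.

We can therefore choose $\varepsilon_L\to0$ so fast that, for every $u\in U$,
$$\sigma_L^{\varepsilon_L}(u)-\sigma_L(u)\to0,\qquad\|\mu_{L,u}^{\varepsilon_L}-\mu_{L,u}\|_{TV}\to0 .$$
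By (1.4) and the second bound in (5.2), $\mu_{L,u_L}^{\varepsilon_L}\to\mu_u$ locally weakly whenever $u_L\to u\in U$.

**Part (B).** Let $\varepsilon\to0$ in Corollary 4.6 to obtain (1.1) on tori. The inequality passes to $\mu_u$ as in the proof of Lemma 6.1. For the linear bound, write $\langle f,\phi\rangle=\sum_eg_e\eta_e$ and minimize $\sum_eg_e^2$ over all such finitely supported flows $g$. The infimum is $\langle f,(-\Delta)^{-1}f\rangle$.

Let $d\ge3$, and let $A_r$ be the average over $Q_r(0)$ of $\phi_x-\mathbb E_{\mu_u}(\phi_x-\phi_0)$. The linear bound and the usual Green function estimate give
$$\mathbb E_{\mu_u}(A_{2r}-A_r)^2\le Cr^{2-d},\qquad\operatorname{Var}_{\mu_u}(\phi_x-A_r)\le C .$$
So $A(\phi)=\lim_jA_{2^j}$ exists almost surely. It satisfies $A(\phi+c)=A(\phi)+c$, and it is unchanged when finitely many heights are changed. Hence the law of $\phi-A(\phi)$ is preserved by Gibbs resampling in every finite set, as in [Sh, Lemma 8.4.1]. It is a Gibbs measure with gradient law $\mu_u$ and bounded variances.

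**Identifying the matrix.** Let $u_L\to u$. By (5.2), the matrices $D^2\sigma_L^{\varepsilon_L}(u_L)$ are bounded above and below. Let $a$ be any subsequential limit, and let $f_n$ satisfy (1.2) with this $a$.

For each $n$ choose $L_n$ far along the subsequence, so that the torus sum in Proposition 6.5 is within $1/n$ of the integral in (1.2). By (L3) we may also require that the law, mean and variance of $\langle f_n,\phi\rangle$ are within $1/n$ of those under $\mu_u$. Proposition 6.5 then shows that the infinite-volume statement of (C) holds with this matrix $a$.

In particular the limiting variances (1.3) are determined by $\mu_u$. They in turn determine $a$, because $\hat g$ can be concentrated near any pair $\pm k\ne0$. So $a=a(u)$ depends only on $u$. We have shown that
$$D^2\sigma_L^{\varepsilon_L}(u_L)\to a(u)\qquad\text{whenever }u_L\to u\in U .$$

**Part (A).** The last display implies that $a(\cdot)$ is continuous and that $D^2\sigma_L^{\varepsilon_L}\to a$ locally uniformly on $U$. Since $\sigma_L^{\varepsilon_L}\to\sigma$ pointwise, $\sigma\in C^2(U)$ and $D^2\sigma=a$. Positive definiteness follows from (5.2).

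**Part (C).** The infinite-volume statement is now proved, with $a=D^2\sigma(u)$. For tori, let $L_n$ and $f_n$ be given. Choose $\varepsilon_n$ so small that regularization changes $\mu_{L_n,u}$ by at most $1/n$ in total variation, and changes the mean and variance of $\langle f_n,\phi\rangle$ by at most $1/n$. These regular models converge locally to $\mu_u$. By the identification above, their Hessians converge to $a(u)$. Proposition 6.5 completes the proof. ∎
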